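\documentclass[oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cr}[Th]{Corollary}
\newtheorem*{ThIntro}{Theorem}
\newtheorem*{Question}{Question}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rk}[Th]{Remark}

\begin{document}

\title{On the Rank and the Dimension of Finite H-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rational cohomology of a connected finite H-space of rank $r\ge 1$ is generated in degrees less than $2^{10}r$. Its dimension is therefore at most quadratic in the rank, as for compact Lie groups. Nothing is assumed about torsion in homology or about associativity of the multiplication. It follows that there are only finitely many homotopy types of finite H-spaces of each rank.
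\end{abstract}

\maketitle

\section{Introduction}

A finite H-space is a connected space of the homotopy type of a finite CW-complex, equipped with a multiplication which has a two-sided homotopy unit. By a theorem of Hopf its rational cohomology is an exterior algebra on generators of odd degrees $d_1\le\dots\le d_r$. The number $r$ is called the \emph{rank}. Browder \cite{Br} showed that a finite H-space satisfies Poincar\'e duality, so that its top homology lies in degree $d_1+\dots+d_r$. This number is called the \emph{dimension}.

The first examples are the compact connected Lie groups. Their classification shows that there are finitely many of them in each dimension, and even of each rank. Finite H-spaces are much more numerous and have not been classified. Nevertheless, Curjel and Douglas \cite{CD} proved that there are only finitely many homotopy types of them in each dimension. This leaves the stronger finiteness property of Lie groups.

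\begin{Question}
Are there only finitely many homotopy types of finite H-spaces of a given rank? How large can the dimension be in terms of the rank?
\end{Question}

In rank one the question contains the problem of Hopf invariant one, solved by Adams \cite{Ad60}. It is a question about the prime $2$, because an odd sphere is an H-space at every odd prime.

The K-theoretic solution of the Hopf invariant problem by Adams and Atiyah \cite{AA} has been extended several times. Hubbuck \cite{Hu69,Hu75} studied H-spaces of small rank, and Wilkerson \cite{Wi} studied mod $p$ loop spaces. Hubbuck and Mimura \cite{HM} proved finiteness in each rank for mod $p$ $A_p$-spaces. We rely on the account of their theorem by Huang and Wu \cite{HW}, who give a short proof in the setting of torsion-free homology. For finite loop spaces the degrees $d_i$ are controlled by the Weyl groups of Dwyer and Wilkerson \cite{DW}.

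The K-theoretic arguments work with a truncated polynomial algebra in the cohomology of a projective space of the H-space. Such an algebra need not exist if the homology has $2$-torsion or if the generators are not primitive. As far as we know, the question has remained open for general finite H-spaces. We answer both of its parts.

\begin{ThIntro}[Th.~\ref{th:degrees}]
Let $X$ be a finite H-space of rank $r\ge1$. Then the generators of $H^*(X;\QQ)$ have degrees less than $2^{10}r$. In particular, $\dim X<2^{10}r^2$.
\end{ThIntro}

Both bounds are optimal up to the constant: the group $SU(r+1)$ has a generator of degree $2r+1$ and has dimension $r^2+2r$.

\begin{ThIntro}[Th.~\ref{th:finite}]
For every $r$ there are only finitely many homotopy types of finite H-spaces of rank $r$.
\end{ThIntro}

Our proof rests on the theorem of Lin \cite{Li82} and Kane \cite{Ka86} that the mod $2$ cohomology of a simply connected finite H-space is generated in odd degrees. It implies that the loop space $\Omega X$ has no $2$-torsion, and we apply the Hopf construction to $\Sigma\Omega X\times\Sigma\Omega X\to X$. As in \cite{AA}, a non-zero cup square in the mapping cone forces a large denominator in the Chern character, while an Adams operation bounds such denominators. The difficulty is that $\Omega X$ may have cells in all even degrees. We use the bar filtration to show that only the algebra generators of $H_*(\Omega X)$ contribute to the bound, and there are at most $2r$ of them.

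\emph{Outline.}
Section~\ref{sec:prelim} describes the homology of the loop space, the bar filtration, and two integrality properties of the Chern character.

Section~\ref{sec:hopf} is the technical core. We study the Hopf construction and obtain restrictions on the generators of $H_*(\Omega X)$ in degrees congruent to $0$ modulo $4$ (Prop.~\ref{prop:even}) and to $2$ modulo $4$ (Prop.~\ref{prop:odd}).

Section~\ref{sec:degrees} combines these restrictions into the linear bound, and Section~\ref{sec:finite} deduces the finiteness theorem.

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim} and~\ref{sec:hopf} we fix a simply connected finite H-space $X$ of rank $r\ge1$, and a topological group $G$ with $BG\simeq X$. We put $R=\ZZ_{(2)}$ and denote the $2$-adic valuation by $\nu$. A class of degree $2k$ is said to have \emph{weight} $k$.

For a ring spectrum $E$ let $I(E)\subset E_*(G)$ be the augmentation ideal, and let $Q(E)=I(E)/I(E)^2$. We use $E=H\FF$, $HR$ and $2$-local connective K-theory $ku$. In the first two cases we write $Q(\FF)$, $Q(R)$, and so on. A reduced cohomology class of $G$ is \emph{primitive} if it vanishes on decomposable elements.

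\subsection{Homology of the loop space}

\begin{Th}[Borel \cite{Bo}, Lin \cite{Li82}, Kane \cite{Ka86}]\label{th:LK}
There is an isomorphism of algebras
$$H^*(X;\FF)\cong\bigotimes_{i=1}^q\FF[x_i]/(x_i^{h_i}),\qquad \deg x_i=2e_i+1,$$
where $e_i\ge1$ and each $h_i\ge2$ is a power of $2$.
\end{Th}

Put $J=\{i: h_i\ge4\}$. The algebra $\Lambda=H_*(G;R)$ is graded commutative because $X$ is an H-space. The structure of its reduction modulo $2$ was studied by Kane \cite{Ka75}. We prove the integral statement that we need.

\begin{Prop}\label{prop:loop}
\leavevmode
\begin{enumerate}
\item The algebra $\Lambda$ is free over $R$ and concentrated in even degrees. It has a presentation
$$\Lambda=R[t_1,\dots,t_q,\ \varphi_j\ (j\in J)]/(f_j\ (j\in J)),$$
where the $f_j$ form a regular sequence. The weights of $t_i$, $\varphi_j$, $f_j$ are $e_i$, $\frac{h_j}{2}(2e_j+1)-1$, $2e_j$ respectively. The cohomology suspension $\sigma x_i\in H^{2e_i}(G;\FF)$ is non-zero.
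\item The linear part of $f_j$ is $2\ell_j$, where the linear forms $\ell_j$ are independent modulo $2$.
\end{enumerate}
Consequently $Q(R)$ is the sum of $R^q$ and of one group $\ZZ/2$ of weight $2e_j$ for each $j\in J$, and $q=r$.
\end{Prop}

\begin{proof}
(1) The Eilenberg--Moore spectral sequence converging to the algebra $H_*(G;\FF)$ starts with
$$\Ext_{H^*(X;\FF)}(\FF,\FF)=\FF[t_i,\varphi_j]/(t_j^2\ (j\in J)).$$
Here $t_i$ has filtration $1$, $\varphi_j$ has filtration $2$, and the weights are as stated. All total degrees are even, so the spectral sequence collapses. Hence $\Lambda$ is even and free over $R$, and $\sigma x_i\neq0$.

Lift the generators to $\Lambda$. The monomials not divisible by any $t_j^2$, $j\in J$, form an $R$-basis. Expanding $t_j^2$ in this basis gives a relation $f_j$. Modulo $2$ it is the sum of $t_j^2$ and monomials of filtration at least $3$. Modulo $2$ these relations therefore present the algebra, and its Poincar\'e series shows that they form a regular sequence. Both statements lift to $R$ by Nakayama's lemma, as $\Lambda$ is free.

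(2) A monomial of filtration at least $3$ is neither linear nor of the form $t_i^2$. So the linear part of $f_j$ has the form $2\ell_j$, and the coefficient of $t_i^2$ in $f_j$ is $\delta_{ij}$ modulo $2$.

For $i\in J$ let $u\in H^{2e_i}(G;R)$ be the coordinate of $t_i$ in the monomial basis. It is primitive modulo $2$, so the coproduct of $u^2$ is $u^2\ot1+2u\ot u+1\ot u^2$ modulo $4$. In other words,
$$\langle u^2,ab\rangle\equiv2\langle u,a\rangle\langle u,b\rangle\pmod4\qquad\text{for }a,b\in I(R).$$
Evaluating $u^2$ on the relation $f_j=0$ gives $\langle u^2,\ell_j\rangle\equiv\delta_{ij}\pmod2$. This proves independence.

The description of $Q(R)$ follows. Finally, $H_*(G;\QQ)$ is a polynomial algebra on generators of degrees $d_1-1,\dots,d_r-1$, so $q=r$.
\end{proof}

\begin{Def}
Let $S$ be the set of weights in which $Q(\FF)$ is non-zero.
\end{Def}

By Prop.~\ref{prop:loop} the set $S$ consists of the weights of the $t_i$ and the $\varphi_j$, so $|S|\le2r$. It contains all the numbers $(d_i-1)/2$, and it contains $2e_j$ for $j\in J$.

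\subsection{The bar filtration}\label{sec:bar}

Filter $X=BG$ by the stages $X_s$ of the bar construction. Thus $X_0$ is a point, $X_1=\Sigma G$ and $X_s/X_{s-1}=\Sigma^sG^{\wedge s}$. For each of our theories $E$ the module $I(E)$ is free over $E_*$. Hence the homology of the subquotients is the reduced bar complex of $E_*(G)$, and the homology of $X_s/X_{s-1}$ lies in degrees congruent to $s$ modulo $2$.

The multiplication of $X$ can be chosen to take $X_i\times X_j$ to $X_{i+j}$, and it then induces the shuffle product on the bar complex (cf.~\cite{Cl}). This does not require associativity. Indeed, Kan's loop group functor applied to the two projections and to the multiplication $X\times X\to X$ gives homomorphisms $G\times G\leftarrow G'\to G$. The first is a homotopy equivalence, so it induces a filtered equivalence of bar constructions. The homeomorphism $BG\times BG\cong B(G\times G)$ takes $X_i\times X_j$ into filtration $i+j$.

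Let $C$ be the cochain complex with $C^s=\tilde H^*(G^{\wedge s};R)$ for $s\ge1$, dual to the bar complex. Then $H^s(C)=\Ext^s_\Lambda(R,R)$, and $H^1(C)$ is the group of primitive classes. Let $u_1,\dots,u_r$ be a homogeneous basis of this group.

\begin{Lm}\label{lm:ext}
The torsion in $H^*(C)$ and in $H^*(C\ot C)$ is killed by $2$. Modulo torsion, $H^3(C\ot C)$ is spanned by the cocycles $(u_i\ot u_j)\ot u_k$ and $u_i\ot(u_j\ot u_k)$.
\end{Lm}

\begin{proof}
Apply Tate's resolution for a complete intersection \cite[Th.~4]{Ta} to the presentation in Prop.~\ref{prop:loop}. It shows that the algebra $\Tor^\Lambda(R,R)$ is the homology of
\begin{equation}\label{eq:tate}
\textstyle\bigwedge(t_i,\varphi_j)\ot R\langle f_j\rangle,\qquad df_j=2\ell_j.
\end{equation}
The first factor is an exterior algebra on classes of homological degree $1$. The second is a divided power algebra on classes of homological degree $2$.

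The $\ell_j$ are part of a basis of the linear forms. So \eqref{eq:tate} is a tensor product of an exterior algebra on $r$ cycles and of complexes with differential $f^{(k)}\mapsto2\ell f^{(k-1)}$. The torsion in its homology is killed by $2$. By the universal coefficient and K\"unneth theorems the same holds for $C$ and $C\ot C$.

We also see that $H^2(C)$ has rank $\binom r2$. Choose $z_i\in I(R)$ with $\langle u_i,z_j\rangle=\delta_{ij}$. For $i<j$ the cocycles $u_i\ot u_j$ are dual to the cycles $[z_i|z_j]-[z_j|z_i]$, so they form a basis of $H^2(C)$ modulo torsion. The last claim follows from the K\"unneth theorem.
\end{proof}

Let $k$ be $R$, $\FF$ or $\QQ$, and let $u\in H^{2e}(G;k)=H^{2e+1}(X_1;k)$ be primitive. Then $u$ extends to $X_2$. For reasons of parity this extension is unique and extends further to $X_3$. The obstruction to extending $u$ to $X_4$ is a class $o(u)\in H^4(C\ot k)$, natural in $k$.

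\begin{Lm}\label{lm:extend}
Let $e\in S$ be odd. Assume that $e=e_i$ for some $i$, or that $e\equiv3\pmod4$. Then there is a primitive class $u\in H^{2e}(G;R)$ which is non-zero modulo $2$ and extends to $X_4$.
\end{Lm}

\begin{proof}
We first find a non-zero primitive $\bar u\in H^{2e}(G;\FF)$ with $o(\bar u)=0$. If $e=e_i$, take $\bar u=\sigma x_i$.

If $e\equiv3\pmod4$, any non-zero primitive will do. To see this, consider the mod $2$ homology spectral sequence of the bar filtration. It is multiplicative, and $E^2=E^3$ is the reduction of the algebra \eqref{eq:tate} modulo $2$. The class $o(\bar u)$ is the composite of $\bar u$ with $d^3\colon E^3_4\to E^3_1$, restricted to total degree $2e+2$. The derivation $d^3$ vanishes on $E^3_s$ for $s\le3$, hence on the decomposable elements of $E_4^3$. The remaining generators of $E^3_4$ are the divided squares $f_j^{(2)}$, of total degree $8e_j+4$. Since $2e+2$ is divisible by $8$, we get $o(\bar u)=0$.

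The group $Q(R)$ has no torsion in odd weights, so $\bar u$ lifts to a primitive class $u$ over $R$. Every rational primitive is a suspension, so $o(u)$ is a torsion element of $H^4(C)$. It is divisible by $2$ because $o(\bar u)=0$. By Lemma~\ref{lm:ext} it is zero.
\end{proof}

\subsection{Connective K-homology and the Chern character}\label{sec:ku}

Write $ku_*=R[v]$. For a space $Y$ we have $ku_*(Y)\ot\QQ=H_*(Y;\QQ)[v]$. For $y\in ku_{2k}(Y)$ define $\ch_jy\in H_{2j}(Y;\QQ)$ by the rational expansion $y=\sum_j v^{k-j}\ch_jy$, and put $\ch y=\sum_j\ch_jy$.

The Adams operation $\psi^3$ is a ring automorphism of $ku$ which multiplies $v$ by $3$ and covers the identity of $HR=ku/v$. Define $T=3^k(\psi^3)^{-1}$ on $ku_{2k}(Y)$. This operator is natural, multiplicative and $R[v]$-linear, and
\begin{equation}\label{eq:T}
\ch_j(Ty)=3^j\ch_jy,\qquad (T-3^k)\,ku_{2k}(Y)\subset v\cdot ku_{2k-2}(Y).
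\end{equation}

The following is the homological form of Adams' integrality theorem.

\begin{Th}[Adams \cite{Ad61}]\label{th:adams}
Let $y\in ku_{2k}(Y)$ and $\xi\in H^{2j}(Y;R)$, where $j\le k$. Then $2^{k-j}\langle\xi,\ch_jy\rangle$ lies in $R$. Modulo $2$ it equals $\langle\Sq^{2(k-j)}\xi,\bar y\rangle$, where $\bar y$ is the image of $y$ in $H_{2k}(Y;\FF)$.
\end{Th}

This bound is stable. For a space without torsion the unstable operation $\psi^2$ improves it. The next lemma is a dual form of a computation of Atiyah \cite{At}.

\begin{Lm}\label{lm:unstable}
If $a\in ku_{2e}(G)$, then $2^{\lfloor e/2\rfloor}\ch a\in H_*(G;R)$.
\end{Lm}

\begin{proof}
Put $c=\lfloor e/2\rfloor$. Choose a homogeneous $R[v]$-basis $\{\beta\}$ of $ku_*(G)$, and write $|\beta|$ for the weight. By Th.~\ref{th:adams} the elements $U_\beta=\sum_j2^{|\beta|-j}\ch_j\beta$ are integral. Their top components form a basis of $H_*(G;R)$, so the $U_\beta$ form a basis as well.

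The $\beta$ also give an $R$-basis of the periodic group $K_0(G)_{(2)}$, which is the continuous dual of the K-cohomology of $G$. Applying the transpose of $\psi^2$ to $a$ gives an element $\sum\lambda_\beta\beta$, with $\lambda_\beta\in R$, whose Chern character is $\sum_j2^j\ch_ja$. Therefore
$$\ch a=\sum_\beta2^{-|\beta|}\lambda_\beta U_\beta.$$
The coefficients with $|\beta|\le c$ lie in $2^{-c}R$. By triangularity, the other coefficients are $R$-linear combinations of coordinates of the classes $\ch_ja$ with $j>c$. These coordinates lie in $2^{j-e}R\subset2^{-c}R$ by Th.~\ref{th:adams}.
\end{proof}

\section{The Hopf construction and the generators of loop homology}\label{sec:hopf}

In this section we obtain two restrictions on the set $S$. We first describe the mechanism.

A generator $a$ of weight $e$ in the homology of $G$ gives two classes in the cone of the Hopf construction. One has weight $n=e+1$ and comes from $a$. The other has weight $2n$ and lifts $a\ot a$. They are connected by the cup square, that is, by $\Sq^{2n}$. If $e$ is even, this operation decomposes, and we find another generator in weight $e-1$. If $e$ is odd, we use instead that the connection produces a denominator $2^n$ in the Chern character.

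In both cases we have to discard the decomposable part of the homology of $G$. Symmetrized tensors with a decomposable factor have lifts coming from the third stage of the bar filtration. For even $e$ these lifts contribute nothing, by instability. For odd $e$ we correct our cohomology class by a half-integral one, so that its values on these lifts depend only on indecomposables. Lemma~\ref{lm:unstable} guarantees that the correction does not destroy the denominator $2^n$.

\subsection{The mapping cones}

Filter $X\wedge X$ by $Y_s=\bigcup_{i+j\le s}X_i\wedge X_j$. Then $Y_2=X_1\wedge X_1$, and the cochain complex of this filtration is $C\ot C$. The Hopf construction is natural, so the filtered multiplication gives a map $h\colon\Sigma(X\wedge X)\to\Sigma X$ which takes $\Sigma Y_s$ to $\Sigma X_s$. On subquotients it induces the shuffle product.

For $s\ge2$ let $P_s$ be the mapping cone of $h\colon\Sigma Y_2\to\Sigma X_s$. We have maps
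$$\Sigma(Y_s/Y_2)\xrightarrow{\ g\ }P_s\xrightarrow{\ \partial\ }\Sigma^2Y_2=\Sigma^4G\wedge G.$$
Here $g$ is induced by $h$, the map $\partial$ collapses $\Sigma X_s$, and the composite is the connecting map of the pair $(\Sigma Y_s,\Sigma Y_2)$.

Let $M(E)$ be the even part of the reduced $E$-homology of $P_2$. Let $\Gamma(E)\subset I(E)\ot_{E_*}I(E)$ be the module of tensors fixed by the transposition.

\begin{Prop}\label{prop:cone}
\leavevmode
\begin{enumerate}
\item There is an exact sequence
$$0\to Q(E)\to M(E)\xrightarrow{\partial}\Gamma(E)\to0.$$
The first map is induced by $\Sigma^2G=\Sigma X_1\subset P_2$ and raises weights by $1$. The second lowers weights by $2$.
\item The module $M(E)$ embeds in $E_*(P_3)$. There is a map $\gamma\colon\Sigma^4G^{\wedge3}\to P_3$, which factors through $g$, such that $\gamma_*$ takes values in $M(E)$ and
$$\partial\gamma_*(t\ot t'\ot b)=\pm(tt'\ot b+b\ot tt').$$
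\item Every even-dimensional cohomology class of $\Sigma X_s$ extends to $P_s$. Suppose that $\xi\in H^{2e+2}(P_2;\FF)$ restricts to $u\in H^{2e}(G;\FF)$ on $\Sigma^2G$, and that $m\in M(\FF)$ satisfies $\partial m=a\ot a$ with $a$ of weight $e$. Then $\langle\Sq^{2e+2}\xi,m\rangle=\langle u,a\rangle^2$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) The even homology of $\Sigma X_2$ is the cokernel $Q(E)$ of the multiplication $I(E)\ot I(E)\to I(E)$, and the odd homology is its kernel. The homology of $\Sigma Y_2$ is $I(E)\ot I(E)$, placed in odd degrees. The map $h_*$ sends $a\ot b$ to the shuffle product $[a|b]-[b|a]$, so its kernel is $\Gamma(E)$.

(2) The space $P_3/P_2=\Sigma(X_3/X_2)$ has even homology. Hence $M(E)$ is the kernel of $\tilde E_{\rm even}(P_3)\to\tilde E_*(P_3/P_2)$.

The space $\Sigma(Y_3/Y_2)$ is a wedge of two copies of $\Sigma^4G^{\wedge3}$. Take the difference of the two inclusions, the second one composed with a cyclic permutation of the factors. In homology this map is
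$$t\ot t'\ot b\longmapsto[t|t']\ot[b]-[b]\ot[t|t'].$$
Let $\gamma$ be its composite with $g$. The shuffle product is graded commutative, so $\gamma_*$ becomes zero in $P_3/P_2$. Up to sign, $\partial\gamma_*(t\ot t'\ot b)$ is the bar differential of the displayed element, which is $-[tt']\ot[b]-[b]\ot[tt']$.

(3) The first claim holds because $\Sigma Y_2$ has no even-dimensional reduced cohomology. The restrictions of $X_1\times X_1\to X_2$ to both axes are homotopic to the inclusion. The usual formula for cup products in the cone of a Hopf construction \cite{Th61,BT} thus gives $\xi^2=\partial^*(u\ot u)$.
\end{proof}

\subsection{Generators of even weight}

Statements like the next one were proved by Thomas \cite{Th63} for primitively generated cohomology, and by Lin \cite{Li87} for associative mod $2$ homology. Here neither assumption is needed.

\begin{Prop}\label{prop:even}
If $e\in S$ is even, then $2^je-1\in S$ for some $j\ge0$.
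\end{Prop}

\begin{proof}
Choose a non-zero primitive $u\in H^{2e}(G;\FF)$. All the classes $u^{2^j}$ are primitive and $S$ is finite, so there is a last non-zero one among them. Replacing $u$ by it, we may assume that $u^2=0$. We show that then $e-1\in S$.

Extend $u$ to $X_3$, and then to a class $\xi\in H^{2e+2}(P_3;\FF)$. Choose $a\in H_{2e}(G;R)$ with $\langle u,a\rangle=1$, and $m\in M(R)$ with $\partial m=a\ot a$. Reduce both modulo $2$. Since $e$ is even, there is the Adem relation
$$\Sq^{2e+2}=\Sq^2\Sq^{2e}+\Sq^1\Sq^{2e}\Sq^1.$$
The image of $\Sq^1$ vanishes on the integral class $m$. So Prop.~\ref{prop:cone}(3) gives
\begin{equation}\label{eq:one}
\langle\Sq^{2e}\xi,\Sq^2_*m\rangle=1,
\end{equation}
where $\Sq^2_*$ is the transpose of $\Sq^2$.

By the Cartan formula $\partial\Sq^2_*m=a'\ot a+a\ot a'$, where $a'=\Sq^2_*a$ has weight $e-1$. If $e-1\notin S$, then $a'$ is decomposable. By Prop.~\ref{prop:cone} we can then write $\Sq^2_*m=\gamma_*z+b$ with $b\in Q(\FF)$.

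The class $\gamma^*\xi$ is the fourfold suspension of a class of degree $2e-2$, so $\Sq^{2e}\gamma^*\xi=0$. Also $\langle\Sq^{2e}\xi,b\rangle=\langle u^2,b\rangle=0$. This contradicts \eqref{eq:one}.
\end{proof}

\subsection{Denominators on the module of indecomposables}

Fix an integer $n\ge r$. Put $S_n=S\cap[1,2n]$ and
$$D=\max_{s\in S_n}\ \sum_{s'\in S_n,\ s'\neq s}\nu(3^s-3^{s'}),$$
with $D=0$ if $S_n$ is empty.

\begin{Lm}\label{lm:split}
\leavevmode
\begin{enumerate}
\item We have $D\le2r\,(4+\log_2(n/r))$.
\item Let $a\in Q(ku)$ have weight $k\le2n$. Then $2^Da=\sum_{s\le k}v^{k-s}a_s$, where $a_s\in Q(ku)$ has weight $s$ and $Ta_s=3^sa_s$.
\item For such $a$ and a primitive class $u\in H^{2j}(G;R)$ we have $\langle u,\ch_ja\rangle\in2^{-D}R$.
\end{enumerate}
\end{Lm}

\begin{proof}
(1) We have $\nu(3^s-3^{s'})\le2+\nu(s-s')$. For fixed $s$, at most $\min(2r,2n/2^t)$ elements $s'\neq s$ of $S_n$ are congruent to $s$ modulo $2^t$. Hence
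$$D\le4r+\sum_{t\ge1}\min(2r,2n/2^t)\le4r+2r\log_2(n/r)+4r.$$

(2) Write $Q_l$ for the part of $Q(ku)$ of weight $l$. If $l\notin S$, then $Q_l=vQ_{l-1}$ by Nakayama's lemma. For every $l$ we have $(T-3^l)Q_l\subset vQ_{l-1}$ by \eqref{eq:T}. Thus
\begin{equation}\label{eq:lower}
\prod_{s'\in S,\ s<s'\le l}(T-3^{s'})\,Q_l\subset v^{l-s}Q_s\qquad\text{for }0\le s\le l.
\end{equation}
Note that $Q_0=0$. In particular, if $S\cap[1,k]$ is empty, then $a=0$.

For $s\in S\cap[1,k]$ let $F_s(z)$ be the product of the factors $z-3^{s'}$ over the other elements $s'$ of $S\cap[1,k]$. By \eqref{eq:lower} we can write
$$F_s(T)a=v^{k-s}b_s,\qquad b_s\in\prod_{s'\in S,\ s'<s}(T-3^{s'})\,Q_s.$$
A second application of \eqref{eq:lower} gives $(T-3^s)b_s=0$. Lagrange's identity $\sum_sF_s(z)/F_s(3^s)=1$ now gives the claim with $a_s=2^DF_s(3^s)^{-1}b_s$.

(3) The Chern character is multiplicative, so $\langle u,\ch_j(-)\rangle$ is defined on $Q(ku)$. By \eqref{eq:T} it vanishes on $a_s$ for $s\ne j$. On $a_j$ it takes a value in $R$.
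\end{proof}

\subsection{Generators of odd weight}

\begin{Prop}\label{prop:odd}
Let $e$ be odd. Assume that there is a primitive class $u\in H^{2e}(G;R)$ which is non-zero modulo $2$ and extends to $X_4$. Then $e+1<128r$.
\end{Prop}

\begin{proof}
Put $n=e+1$. We may assume that $n\ge r$, and we define $D$ as above. By Prop.~\ref{prop:cone}(3) the class $u$ extends to some $\xi\in H^{2n}(P_4;R)$.

\emph{Step 1. Correction of $\xi$.}
The restriction of $g^*\xi$ to $\Sigma(Y_3/Y_2)$ is an element of $(C\ot C)^3$. It is a cocycle because it extends to $\Sigma(Y_4/Y_2)$. By Lemma~\ref{lm:ext} there are an $R$-linear combination $\omega$ of threefold tensor products of the classes $u_i$, and an element $\eta\in(C\ot C)^2=\tilde H^*(G\wedge G;R)$ of weight $n-2$, such that
$$2(g^*\xi-\omega)=g^*\partial^*\eta\qquad\text{on }\Sigma(Y_3/Y_2).$$
Put $\xi'=\xi-\frac12\partial^*\eta\in H^{2n}(P_4;\QQ)$. Then $\gamma^*\xi'$ is an $R$-linear combination of the classes $u_i\ot u_j\ot u_k$.

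For homogeneous $m\in M(ku)$ define
$$\chi(m)=\langle\xi',\ch_nm\rangle\in\QQ.$$
This function satisfies $\chi(vm)=\chi(m)$ and $\chi(Tm)=3^n\chi(m)$.

\emph{Step 2. A large denominator.}
Choose $a\in I(ku)$ of weight $e$ such that $\langle u,\ch_ea\rangle$ is odd. Choose $m_0\in M(ku)$ of weight $2n$ with $\partial m_0=a\ot a$. By Th.~\ref{th:adams} and Prop.~\ref{prop:cone}(3), the number $2^n\langle\xi,\ch_nm_0\rangle$ is odd.

Since $e$ is odd, Lemma~\ref{lm:unstable} shows that $2^{e-1}\ch(a\ot a)$ is integral. Hence
$$2^n\cdot\tfrac12\langle\eta,\ch_{n-2}(a\ot a)\rangle\in2R.$$
We conclude that
\begin{equation}\label{eq:big}
\nu(\chi(m_0))=-n.
\end{equation}

\emph{Step 3. A bound for the denominator.}
Put $N=2^{-3D-1}R$. In weights at most $2n$, the function $\chi$ takes values in $N$ on the following elements of $M(ku)$.
\begin{enumerate}
\item[(a)] Elements of $Q(ku)$. Here $\chi=\langle u,\ch_e(-)\rangle$, and Lemma~\ref{lm:split}(3) applies.
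\item[(b)] Elements $\gamma_*(t\ot t'\ot b)$. By Step 1 the value of $\chi$ is an $R$-linear combination of products of three numbers, each covered by Lemma~\ref{lm:split}(3).
\item[(c)] Elements of weight at most $n$. For these $\ch_n$ is integral, and so is $2\xi'$.
\end{enumerate}

Let $b,b'\in I(ku)$ be homogeneous, of total weight at most $2n-2$. Choose $m\in M(ku)$ with $\partial m=b\ot b'+b'\ot b$, and put
$$\{b,b'\}=\chi(m)\in\QQ/N.$$
By (a) this does not depend on $m$. The pairing is symmetric and $R$-bilinear, and it does not change when an argument is multiplied by $v$. By (b) it depends only on the images of $b$ and $b'$ in $Q(ku)$. By (c) it vanishes if the total weight is at most $n-2$. Since $\partial$ lowers weights by $2$, we also have
\begin{equation}\label{eq:eigen}
\{Tb,Tb'\}=3^{n-2}\{b,b'\}.
\end{equation}

Apply Lemma~\ref{lm:split}(2) to the image of $a$ in $Q(ku)$. As $\{a,a\}$ is the class of $2\chi(m_0)$, we obtain
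$$2^{2D+1}\chi(m_0)=\sum_{s,s'\le e}\{a_s,a_{s'}\}\qquad\text{in }\QQ/N.$$
The terms with $s+s'\le n-2$ are zero. By \eqref{eq:eigen} every other term is killed by $3^i-1$, where $i=s+s'-n+2$. Here $0<i\le n$, so $\nu(3^i-1)\le2+\log_2n$. Together with \eqref{eq:big} this gives
$$n\le(2D+1)+(2+\log_2n)+(3D+1)=5D+4+\log_2n.$$

\emph{Step 4. Conclusion.}
Put $\rho=n/r$. We divide by $r$ and use Lemma~\ref{lm:split}(1) and the inequality $4+\log_2r\le4r$. The result is
$$\rho\le44+11\log_2\rho.$$
This fails for $\rho=128$, and the function $\rho-11\log_2\rho$ increases for $\rho\ge128$. Hence $n<128r$.
\end{proof}

\section{Degrees of the generators}\label{sec:degrees}

The two restrictions of Section~\ref{sec:hopf} bound the whole set $S$.

\begin{Prop}\label{prop:all}
Let $X$ be a simply connected finite H-space of rank $r\ge1$. Then every $e\in S$ satisfies $e<512r$.
\end{Prop}

\begin{proof}
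We distinguish four cases.

(i) Let $e$ be odd, and assume that $e=e_i$ for some $i$ or that $e\equiv3\pmod4$. Then $e+1<128r$ by Lemma~\ref{lm:extend} and Prop.~\ref{prop:odd}.

(ii) Let $e$ be divisible by $4$. By Prop.~\ref{prop:even} some number $2^je-1$ lies in $S$. It falls under (i), so $e<128r$.

(iii) Let $e$ be odd and not covered by (i). Then $e$ is the weight $\frac{h_j}2(2e_j+1)-1$ of some $\varphi_j$. For $h_j\ge8$ this number is congruent to $3$ modulo $4$. Therefore $h_j=4$ and $e=4e_j+1$.

If $e_j$ is odd, then $e_j+1<128r$ by (i). If $e_j$ is even, then (ii) applies to $2e_j\in S$ and gives $2e_j<128r$. In both situations $e+1<512r$.

(iv) Let $e$ be even. By Prop.~\ref{prop:even} there is an odd $e'\in S$ with $e\le e'+1$. By (i) and (iii) we get $e<512r$.
\end{proof}

We recall the standard passage to the universal cover. Let $X$ be any finite H-space, and let $\ZZ^b$ be the quotient of the abelian group $\pi_1X$ by its torsion. The corresponding cover $X'$ is an H-space, and the multiplication gives an equivalence
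\begin{equation}\label{eq:torus}
X\simeq(S^1)^b\times X'.
\end{equation}
Thus $X'$ is finitely dominated and has finite fundamental group. Its universal cover $\tilde X$ has finitely generated homology, so it is a simply connected finite H-space. Deck transformations are homotopic to the identity, and hence $H^*(\tilde X;\QQ)=H^*(X';\QQ)$.

\begin{Th}\label{th:degrees}
Let $X$ be a finite H-space of rank $r\ge1$. Then the generators of $H^*(X;\QQ)$ have degrees less than $2^{10}r$. In particular, $\dim X<2^{10}r^2$.
\end{Th}

\begin{proof}
By \eqref{eq:torus} the degrees $d_i>1$ are those of $\tilde X$, whose rank is at most $r$. Each of them has the form $2e+1$, where $e$ belongs to the set $S$ of $\tilde X$. Now apply Prop.~\ref{prop:all}.
\end{proof}

\begin{Rk}
We have not tried to optimize the constant. The group $E_8$, of rank $8$, has a generator of degree $59$, so the constant in the bound on degrees cannot be lowered to $7$.
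\end{Rk}

\begin{Cr}
Let $X$ be a simply connected finite H-space of rank $r\ge1$, and let $p\ge2^9r$ be a prime. Then $X$ is $p$-locally a product of odd spheres.
\end{Cr}

\begin{proof}
Harper \cite{Ha} proved that if $2p-1\ge d_r$, then a finite H-space is $p$-locally a product of odd spheres and lens spaces. Th.~\ref{th:degrees} gives this inequality, and lens spaces do not occur because $X$ is simply connected.
\end{proof}

\section{Finiteness of the number of homotopy types}\label{sec:finite}

\begin{Th}[Curjel--Douglas \cite{CD}]\label{th:CD}
For every $d$ there are only finitely many homotopy types of connected finite CW-complexes of dimension at most $d$ which admit an H-space structure.
\end{Th}

\begin{Th}\label{th:finite}
For every $r$ there are only finitely many homotopy types of finite H-spaces of rank $r$.
\end{Th}

\begin{proof}
Let $X$ have rank $r$, and put $d=d_1+\dots+d_r$. By Th.~\ref{th:degrees} we have $d\le2^{10}r^2$. In view of Th.~\ref{th:CD}, it suffices to show that $X$ is equivalent to a finite complex of dimension at most $\max(3,d)$. Since $X$ has the homotopy type of a finite complex, a theorem of Wall \cite{Wa} reduces this to the vanishing of the cohomology of $X$ in degrees above $d$, with arbitrary local coefficients.

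We use the notation of \eqref{eq:torus}. As $X'$ is finitely dominated, there is a largest $k$ such that $H^k(X';\mathcal M)\neq0$ for some local system $\mathcal M$. The functor $H^k(X';-)$ is right exact. If $\pi\colon\tilde X\to X'$ is the finite covering map, the surjection $\pi_*\pi^*\mathcal M\to\mathcal M$ shows that $H^k(\tilde X;\pi^*\mathcal M)\ne0$.

The simply connected space $\tilde X$ satisfies Poincar\'e duality in dimension $d-b$ by \cite{Br}, so $k\le d-b$. The required vanishing for $X\simeq(S^1)^b\times X'$ follows.
\end{proof}

\end{document}
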